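\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Real}{Re}

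\title[Spectral synthesis for infinite systems]{Spectral synthesis for infinite systems of difference-differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that exponential solutions span a dense subspace of the solutions of any linear system of difference-differential equations with constant coefficients on $\R^d$. There may be infinitely many equations and unknowns, and the shifts may generate a group of infinite rank. In particular, spectral synthesis holds for every translation invariant space of continuous functions that is closed under pointwise convergence. The proof combines the Ax--Schanuel theorem with uniform volume bounds and Kummer theory.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{History}

A translation invariant space of functions on $\R^d$ admits \emph{spectral synthesis} if the functions $P(x)e^{a\cdot x}$ it contains, with $P$ a polynomial, span a dense subspace. Schwartz \cite{Sch} proved this for every closed invariant subspace of $C^\infty(\R)$. In higher dimension it holds for the solutions of one convolution equation \cite{Mal}, and for systems of partial differential equations with constant coefficients \cite{Ehr,Pal}. Gurevich \cite{Gur} showed that it fails for general convolution systems when $d\geq2$.

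Difference-differential equations, which are the convolution equations with finitely supported kernels, lie between these results. They were studied by Berenstein--Taylor \cite{BTa} and Berenstein--Yger \cite{BY1,BY2}, whose papers are the closest published work known to us. Those papers treat finitely many equations, under restrictions on the dimension, the shifts, or the behavior of the symbols near their common zeros.

Infinite systems raise a further difficulty. The ring of operators is not Noetherian, and a system need not be equivalent to a finite subsystem: consider $\phi(x+2^{-k})=\phi(x)$ for $k\geq1$. Synthesis also does not pass to intersections, as Gurevich's example shows. If no regularity is imposed on the solutions, then synthesis holds for finite systems of difference equations but fails for infinite ones. Indeed, it holds on a discrete abelian group exactly when the group has finite torsion-free rank \cite{LS}. We show that this failure disappears for continuous solutions.

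\subsection{Statement of Results}

Let $\cE=C^\infty(\R^d)$, with complex values. Let $\cR$ be the $\C$-algebra of functions on $\C^d$ generated by $z_1,\dots,z_d$ and all $e^{\lambda\cdot z}$ with $\lambda\in\R^d$. It acts on $\cE$, with $z_j$ acting as $\partial/\partial x_j$ and $e^{\lambda\cdot z}$ as translation by $\lambda$.

Let $I$ be any set. A \emph{system} is a subset $\cF$ of the free module $\cR^{(I)}$. A \emph{solution} is an element $\phi\in\cE^I$ with $\sum_iF_i\phi_i=0$ for all $F\in\cF$. A solution is \emph{exponential} if $\phi_i=P_i(x)e^{a\cdot x}$ for polynomials $P_i$ and a single $a\in\C^d$. We give $\cE^I$ the product topology.

\begin{thm}\label{main}
For every system $\cF\subset\cR^{(I)}$, the exponential solutions span a dense subspace of the space of all solutions.
\end{thm}

\begin{cor}\label{pointwise}
Let $V\subset C(\R^d)$ be a translation invariant subspace which is closed in $C(\R^d)$ for the topology of pointwise convergence. Then every element of $V$ is a locally uniform limit of finite sums of functions $P(x)e^{a\cdot x}$ belonging to $V$.
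\end{cor}

These follow from a local-global principle. Put
\[w(z)=(2+|z|)e^{|\Real z|}.\]
Let $\cA$ be the ring of entire functions bounded by some power of $w$, and let $\cO_a$ be the ring of holomorphic germs at $a\in\C^d$. Let $S\subset\cR$ be the multiplicative set generated by $\C^*$ and the functions $\lambda\cdot z-c$ with $0\neq\lambda\in\R^d$ and $c\in\C$. Finally let $\cH$ be the ring of entire functions lying in $S^{-1}\cR$. Division by a linear polynomial preserves $\cA$ when the quotient is entire, so $\cR\subset\cH\subset\cA$.

\begin{thm}\label{localglobal}
Each $\cO_a$ is flat over $\cH$. For every $\cH$-module $M$, each element of
\[N(M):=\ker\Big(\cA\otimes_\cH M\to\prod_{a\in\C^d}(\cO_a\otimes_\cH M)\Big)\]
is annihilated by a dense ideal of $\cA$.
\end{thm}

Dense ideals are defined in \S\ref{dense}. A one-variable version of $\cH$ was used for delay equations by Gl\"using-L\"uer\ss en \cite{GL}.

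\subsection{Outline of the proof}

Modules killed by an element of $S$ are handled by induction on $d$. After inverting $S$, we reduce to residue fields of finitely generated subrings of $\cR$. There are three steps.

First, by Ax's theorem (\S\ref{differential}), a prime of such a subring either contains a square subsystem with nonzero Jacobian, or is generically cut out by equations with independent differentials. The second case is covered by Skoda's division theorem (\S\ref{division}).

Second, in the first case we need multipliers which tend to $1$ and vanish at almost all nondegenerate zeros of the subsystem. The Jacobian can be extremely small at these zeros. In \S\ref{zeros} we use a uniform volume bound to approximate them by well-conditioned zeros of triangular systems.

Third, we must control chains of primes as the group of shifts grows. This is done by Kummer theory in \S\ref{primes}. We prove flatness in \S\ref{flat} and conclude in \S\ref{final}.

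\section{Dense ideals and uniform bounds}\label{dense}

We write $\cA_n$, $\cH_n$ when the number of variables needs to be shown.

\subsection{Dense ideals}

By the Paley--Wiener--Schwartz theorem, $\cA$ consists of the transforms $f(z)=\langle\mu_t,e^{t\cdot z}\rangle$ of compactly supported distributions $\mu$. It acts on $\cE$ by $(f\phi)(x)=\langle\mu_t,\phi(x+t)\rangle$, extending the action of $\cR$.

\begin{defn}
An ideal of $\cA$ is \emph{dense} if it annihilates no nonzero element of $\cE$. An $\cA$-module is \emph{negligible} if each of its elements has dense annihilator.
\end{defn}

\begin{lemma}\label{formal}\
\begin{enumerate}
\item A product of two dense ideals is dense. Negligible modules are closed under submodules, quotients, extensions and filtered colimits.
\item A negligible $\cO_a$-module is zero.
\item If $\pi:\C^d\to\C^n$ is linear with real coefficients, the pullback of a dense ideal of $\cA_n$ generates a dense ideal of $\cA_d$.
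\item An ideal is dense if it contains a sequence $\chi_\nu$ which tends to $1$ pointwise and satisfies $|\chi_\nu|\leq w^N$ for a fixed $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) only extensions need comment. Let $M'$ and $M/M'$ be negligible, let $x\in M$, and suppose $\Ann(x)$ kills $\phi$. If $fx\in M'$, then $\Ann(fx)$ kills $f\phi$, so $f\phi=0$. These $f$ form a dense ideal, so $\phi=0$.

A dense ideal does not kill $e^{a\cdot x}$, so it contains a unit of $\cO_a$. This gives (2). For (3), write $\pi(z)=(\lambda_j\cdot z)_j$. If $\pi^*f$ kills $\phi$, then $f$ kills each of the functions $t\mapsto\phi(x+\sum t_j\lambda_j)$. In (4) the corresponding distributions have support in a fixed ball. Parseval's formula and dominated convergence then give $\chi_\nu\phi\to\phi$ pointwise.
\end{proof}

\subsection{Uniform bounds}

We use three standard facts. The first two come from the o-minimality of $\R_{\mathrm{an}}$ \cite{vdDM}.

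\begin{itemize}
\item[(U1)] For fixed $\Phi\in\cR^d$, the number of nondegenerate solutions of $\Phi=\zeta$ in a ball of radius $1$ is bounded independently of $\zeta$ and of the ball.
\item[(U2)] The members of a definable family of $k$-dimensional subsets of the unit ball have uniformly bounded $k$-dimensional volume.
\item[(U3)] Let $\Phi:B(a,1)\subset\C^n\to\C^n$ be holomorphic and bounded by $T\geq2$, with Jacobian determinant $J\neq0$ at $a$. Put $\rho=|J|^2T^{-C}$, for a suitable $C$ depending only on $n$. Then $\Phi$ has an inverse branch $\Psi:B(\Phi(a),\rho)\to B(a,1)$ with $\Psi(\Phi(a))=a$.
\end{itemize}

For (U1), the translates of $\Phi$ span a finite-dimensional space, so their restrictions to the unit ball lie in a definable family. Fact (U2) follows by bounding the degrees of coordinate projections, as in \cite[\S3]{BTs}. Fact (U3) is the quantitative inverse function theorem, and the Schwarz lemma adds that $|\Psi(\zeta)-a|\leq|\zeta-\Phi(a)|/\rho$.

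\section{Differential algebra}\label{differential}

\begin{thm}[Ax {\cite[Theorem 3]{Ax}}]\label{ax}
Let $K$ be a field of characteristic zero and $\cD$ a set of derivations of $K$ with field of constants $C$. Let $x_1,\dots,x_n\in K$ be $\Q$-linearly independent modulo $C$. Let $y_j\in K^*$ satisfy $Dy_j=y_jDx_j$ for all $D\in\cD$. Then
\[\trdeg_CC(x,y)\geq n+\rk(Dx_j)_{D,j}.\]
\end{thm}

Now let $k$ have characteristic zero, and let $K=k(x_1,\dots,x_n,y_1,\dots,y_n)$ with all $y_j\neq0$. For $m\in\Z^n$ put $x_m=\sum m_jx_j$ and $y_m=\prod y_j^{m_j}$. Call a nonzero subgroup $L\subset\Z^n$ \emph{tight} if
\[\trdeg_kk(x_m,y_m:m\in L)\leq\rk L.\]
Let $\cD$ be the $K$-vector space of $k$-derivations $D$ of $K$ with $Dy_j=y_jDx_j$ for all $j$. On polynomials in $X,Y$ put $\partial_j=\partial/\partial X_j+Y_j\,\partial/\partial Y_j$.

\begin{lemma}\label{dichotomy}\
\begin{enumerate}
\item Suppose there is a tight subgroup. Then after a change of basis of $\Z^n$ there are $s\geq1$ and $P_1,\dots,P_s\in k[X_1,\dots,X_s,Y_1,\dots,Y_s]$ such that $P_i=0$ and $\det(\partial_jP_i)\neq0$ at $(x_j,y_j)_{j\leq s}$.
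\item Suppose there is none. Then $\dim\cD=\trdeg_kK-n$, and the constants of $\cD$ are algebraic over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the field of constants, and let $L_0=\{m:x_m\in C\}$. Then $L_0$ is saturated, and $y_m\in C$ for $m\in L_0$. Since $\cD$ is defined by $n$ linear conditions, the number $\epsilon=\dim\cD-\trdeg_kK+n$ is nonnegative. Theorem \ref{ax}, applied to a basis of a complement of $L_0$, gives $\trdeg_CK\geq n-\rk L_0+\dim\cD$. That is,
\begin{equation}\label{constants}
\trdeg_kC\leq\rk L_0-\epsilon.
\end{equation}
So $L_0$ is zero or tight. This proves (2).

For (1), replace $\Z^n$ by a saturated tight subgroup of least rank, and $K$ by the field it generates. Suppose $\cD\neq0$. Then $\epsilon\geq1$, so $L_0\neq0$ by \eqref{constants}. Also $L_0\neq\Z^n$, which contradicts minimality. Hence $\cD=0$. But $\cD$ is the space of $v\in K^n$ with $\sum_j(\partial_jP)(x,y)v_j=0$ for all $P$ vanishing at $(x,y)$. So $n$ of these linear conditions are independent.
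\end{proof}

\section{Nondegenerate zeros}\label{zeros}

Call a subset of $\C^n$ \emph{thin} if the functions in $\cA_n$ vanishing at all but finitely many of its points form a dense ideal. The aim of this section is the following.

\begin{prop}\label{thin}
Let $F_i(z)=P_i(z,e^{z_1},\dots,e^{z_n})$ for $1\leq i\leq n$, where the $P_i$ are polynomials. Then the set $\Sigma$ of nondegenerate common zeros of the $F_i$ is thin.
\end{prop}

\subsection{Approximations}

Suppose the proposition fails. Thin sets are closed under subsets and finite unions, so there is an ultrafilter $\omega$ on $\Sigma$ containing no thin set. The words ``almost all'' and all limits in $p\in\Sigma$ refer to $\omega$.

Let $\mathbf K$ be the field of functions $\Sigma\to\C$ modulo equality almost everywhere. Call $h\in\mathbf K$ \emph{moderate} if $|h|\leq w^N$ almost everywhere for some $N$. Call it \emph{small} if $|h|\leq w^{-N}$ almost everywhere for each $N$. The moderate elements form a valuation ring, whose maximal ideal consists of the small elements. Let $\mathbf k$ be its residue field.

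A change of coordinates in $\mathrm{GL}_n(\Z)$ preserves all these notions. It also preserves the form of the equations, after multiplying them by exponentials.

\begin{defn}
An \emph{approximation of length $s$} consists of a set $\Sigma'\in\omega$, a map $c:\Sigma'\to\C^s$, and functions $e_b\in\cA_s$ for $b\in c(\Sigma')$, such that:
\begin{enumerate}
\item $p_j-c_j(p)$ is small for $j\leq s$;
\item $e_b(b')=\delta_{bb'}$ for $b,b'\in c(\Sigma')$;
\item $|e_{c(p)}(z)|\leq w(p)^Nw(z)^N$ for some $N$ and all $p\in\Sigma'$, $z\in\C^s$.
\end{enumerate}
\end{defn}

There is a trivial approximation of length $0$. Fix one of length $s<n$, and put $m=n-s$. Let $\mathbf K_c\subset\mathbf K$ be the subfield of functions factoring through $c$. Its moderate elements reduce to a subfield $\mathbf k_c\subset\mathbf k$. Put $g(p)=(p_j,e^{p_j})_{j>s}$, and let $\bar g\in\mathbf k^{2m}$ be its reduction.

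\begin{lemma}\label{residual}
We have $\trdeg_{\mathbf k_c}\mathbf k_c(\bar g)\leq m$.
\end{lemma}

The proof uses Weierstrass polydiscs for analytic sets of bounded volume, in the manner of Binyamini--Novikov \cite{BN}.

\begin{proof}
For $b\in\C^s$ consider the equations
\[P_i(b+x,u,e^{b+x},v)=0,\qquad x\in\C^s,\quad |x|<1,\quad (u,v)\in\C^{2m}.\]
The solutions at which the $n$ differentials are independent form a manifold $Y_b$ of dimension $m$. Put $x(p)=(p_1,\dots,p_s)-c(p)$. Then $(x(p),g(p))\in Y_{c(p)}$ for almost all $p$.

Let $A_b$ be the closure in $\{|x|<1\}\times\C^{2m+1}$ of the set of points $(x,\xi)$ with $\xi=t(1,u,v)$, $t\neq0$ and $(x,u,v)\in Y_b$. It is a union of irreducible components of the set defined by the homogenized equations. So it is analytic of pure dimension $m+1$. It is invariant under scaling of $\xi$.

The $A_b$ belong to a definable family with parameters $(b,e^b)$. By (U2), their volumes in the unit ball are bounded. Let $A$ be the limit of $A_{c(p)}$ in the compact metrizable space of closed subsets of the open unit ball. By Bishop's theorem \cite{Bis}, a limit of analytic sets of pure dimension $m+1$ and bounded volume is analytic of the same dimension. This applies to $A$, and $0\in A$.

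Choose linear coordinates $(\sigma,\tau)$, with $\sigma\in\C^{m+1}$, and a small polydisc $U=U'\times U''$ about $0$, such that $A$ misses $\overline{U'}\times\partial U''$. The same then holds for $A_b$, where $b=c(p)$, for almost all $p$. So $A_b\cap U\to U'$ is a branched cover, and its degree is bounded in terms of the volume. Let $\tau_i(\sigma)$ be the points of its fibers, with multiplicity. For a linear form $\ell$ put
\[Q_{b,\ell}(\sigma,\tau)=\prod_i\big(\ell(\tau)-\ell(\tau_i(\sigma))\big).\]
This function is holomorphic on $U$, is bounded independently of $b$, and vanishes on $A_b$. Let $Q_\ell$ be the limit of $Q_{c(p),\ell}$. If $(\sigma,\tau)\in U\setminus A$, the limits of the $\tau_i(\sigma)$ differ from $\tau$, so $Q_\ell(\sigma,\tau)\neq0$ for general $\ell$. Thus the common zeros of the $Q_\ell$ lie in $A$.

Near $0$, write $Q_{b,\ell}=\sum_jQ_{b,\ell,j}(x,\xi)$ with $Q_{b,\ell,j}$ homogeneous of degree $j$ in $\xi$. The coefficients of $Q_{b,\ell,j}$ are holomorphic on a fixed neighborhood of $x=0$ and bounded independently of $b$. By scaling invariance, $Q_{b,\ell,j}$ vanishes on $A_b$ over that neighborhood. Therefore the forms $R_{\ell,j}(\xi)=Q_{c(p),\ell,j}(0,\xi)$ satisfy
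\[|R_{\ell,j}(1,g(p))|\leq C_{\ell,j}\,|x(p)|\,(1+|g(p)|)^j,\]
and the right side is small.

The coefficients of $R_{\ell,j}$ lie in the ring $\mathbf B$ of bounded elements of $\mathbf K_c$. This is a local $\C$-algebra, with residue map given by the limit. Let $T\subset\mathbb P^{2m}_{\mathbf B}$ be defined by all the $R_{\ell,j}$. Near $0$, the cone over its closed fiber lies in $A\cap\{x=0\}$. So the closed fiber has dimension at most $m$, and it misses a linear space of codimension $m+1$ defined over $\C$. By properness every fiber of $T$ misses this linear space, and so has dimension at most $m$. As $[1:\bar g]$ is a $\mathbf k$-point of $T\otimes\mathbf k_c$, the lemma follows.
\end{proof}

\begin{lemma}\label{extend}
After a change of the last $m$ coordinates, there is an approximation of length greater than $s$.
\end{lemma}

\begin{proof}
The reductions of the $e^{p_j}$ are nonzero. By Lemma \ref{residual}, the group $\Z^m$ is tight for $\bar g$ over $\mathbf k_c$. Apply Lemma \ref{dichotomy}(1), and lift the coefficients of the resulting polynomials to moderate elements of $\mathbf K_c$.

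We obtain $t\geq1$ and maps $G_b:\C^t\to\C^t$, polynomial of bounded degree in $(u,e^u)$, which depend only on $b=c(p)$. At $(p_{s+1},\dots,p_{s+t})$ the value of $G_{c(p)}$ is small, and its Jacobian has moderate inverse. By (U3), $G_{c(p)}$ has a zero $c'(p)$ at small distance from this point. The Jacobian at $c'(p)$ also has moderate inverse.

For a nondegenerate zero $a$ of $G_b$, set
\[M_{b,a}(u)=\int_0^1dG_b\big(a+\theta(u-a)\big)\,d\theta.\]
Since $M_{b,a}(u)(u-a)=G_b(u)$, the determinant of $M_{b,a}$ vanishes at every other zero of $G_b$. After shrinking $\Sigma'$, the map $(c,c')$ and the functions
\[e_{(b,a)}(z,u)=e_b(z)\,\frac{\det M_{b,a}(u)}{\det M_{b,a}(a)}\]
form an approximation of length $s+t$.
\end{proof}

\subsection{Multipliers}

\begin{proof}[Proof of Proposition \ref{thin}]
By Lemma \ref{extend} there is an approximation of length $n$. We may assume $|p-c(p)|<1$ on $\Sigma'$. By (U1) the fibers of $c$ have bounded size, so we may shrink $\Sigma'$ to make $c$ injective. Write $e_p$ for $e_{c(p)}$. By (U1) again, $\sum_{p\in\Sigma}w(p)^{-2n-1}<\infty$.

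For each $p$, one of the functions $h=e^{\pm z_k}$ or $h=z_je^{\pm z_k}$ satisfies $|h(c(p))|\gg w(p)^{1/n}$. Multiplying $e_p$ by a fixed high power of $h/h(c(p))$, we arrange that
\[|e_p(z)|\leq C\,w(p)^{-2n-1}w(z)^N.\]
Put $T_{qp}=e_p(q)-\delta_{pq}=e_p(q)-e_p(c(q))$. Cauchy's estimates give
\[\sum_p|T_{qp}|\leq C'w(q)^N|q-c(q)|.\]
After shrinking $\Sigma'$ once more, $T$ has norm at most $1/2$ on $\ell^\infty(\Sigma')$.

Let $a^\nu=(1+T)^{-1}\mathbf 1_{\{|p|>\nu\}}$. Then $\|a^\nu\|_\infty\leq2$. The operator $T$ preserves bounded pointwise convergence, so the Neumann series shows that $a_p^\nu\to0$ for each $p$ as $\nu\to\infty$. The functions
\[\chi_\nu=1-\sum_{p\in\Sigma'}a_p^\nu e_p\]
therefore satisfy the hypotheses of Lemma \ref{formal}(4). They vanish at every $q\in\Sigma'$ with $|q|>\nu$. So $\Sigma'$ is thin, contrary to the choice of $\omega$.
\end{proof}

\section{Division estimates}\label{division}

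We use Skoda's theorem \cite{Sko} in the following form. Let $F=(F_1,\dots,F_k)\not\equiv0$ be entire on $\C^d$, let $\beta>k-1$, and let $\psi$ be plurisubharmonic. If $f$ is entire and $\int|f|^2|F|^{-2\beta-2}e^{-\psi}<\infty$, then $f=\sum F_ih_i$ with $h_i$ entire and $\int|h|^2|F|^{-2\beta}e^{-\psi}<\infty$.

Let $F_1,\dots,F_r\in\cR$, and let $J\not\equiv0$ be an $r\times r$ minor of $(\partial F_i/\partial z_j)$, with $J=1$ if $r=0$. For $0\leq k\leq r$, let $X_k$ be the manifold $\{F_1=\dots=F_k=0,\ J\neq0\}$.

\begin{lemma}\label{divide}
If $f\in\cA$ vanishes on $X_k$, then $J^3f\in(F_1,\dots,F_k)\cA$.
\end{lemma}

\begin{proof}
We may assume $k\geq1$, and that $J$ is the Jacobian of $\Phi=(F_1,\dots,F_r,z_{r+1},\dots,z_d)$. Put $F=(F_1,\dots,F_k)$. On $B(z,1)$, both $\Phi$ and $f$ are bounded by $w(z)^{O(1)}$.

Suppose $J(z)\neq0$, and take $\Psi$ and $\rho=|J(z)|^2w(z)^{-O(1)}$ as in (U3). If $|F(z)|<\rho$, then $f\circ\Psi$ has a zero at distance $|F(z)|$ from $\Phi(z)$. The Schwarz lemma then gives $|f(z)|\leq w(z)^{O(1)}|F(z)|/\rho$. This bound is trivial if $|F(z)|\geq\rho$. So everywhere
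\[|J^2f|\leq w^{O(1)}|F|.\]

Take $\beta=k-\frac12$. By (U1) and the change of variables $\zeta=\Phi$,
\[\int_{B(z,1)}|J|^2|F|^{-2\beta}\ll\int_{|\zeta|\leq w(z)^{O(1)}}|(\zeta_1,\dots,\zeta_k)|^{-2\beta}\leq w(z)^{O(1)}.\]
Hence Skoda's theorem applies to $J^3f$, with $\psi$ a large multiple of $\log w$. The resulting $h_i$ lie in $\cA$ by the mean value inequality.
\end{proof}

\begin{cor}\label{koszul}
For $\cB=\cA$ or $\cB=\cO_a$, the Koszul complex of $F_1,\dots,F_r$ on $\cB[1/J]$ is exact in positive degrees.
\end{cor}

\begin{proof}
It suffices to show that $F_{k+1}$ acts injectively on $\cB[1/J]/(F_1,\dots,F_k)$. For $\cA$ this follows from Lemma \ref{divide}, since $X_k\setminus X_{k+1}$ is dense in $X_k$. For $\cO_a$, the kernel of $F_{k+1}$ on the coherent sheaf $\cO/(F_1,\dots,F_k)$ is supported in $\{J=0\}$. So its stalks are killed by powers of $J$.
\end{proof}

\section{Prime ideals}\label{primes}

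Assume $d\geq1$. The letter $\Lambda$ denotes a finitely generated subgroup of $\R^d$ containing $\Z^d$, with basis $\lambda_1,\dots,\lambda_n$. The ring $\cR_\Lambda=\C[z][e^{\lambda\cdot z}:\lambda\in\Lambda]$ is a Laurent polynomial ring over $\C[z]$, of dimension $d+n$. The ring $\cR$ is the directed union of the $\cR_\Lambda$, and is free over each of them.

Let $\p\subset\cR_\Lambda$ be a prime disjoint from $S$, with residue field $\kappa=\kappa(\p)$. The images of $\lambda_j\cdot z$ and $e^{\lambda_j\cdot z}$ generate $\kappa$, so \S\ref{differential} applies with $k=\C$. Call $\p$ \emph{tight} if there is a tight subgroup, and \emph{loose} otherwise. A prime containing a tight prime is tight.

\subsection{Residue fields}

\begin{lemma}\label{tight}
If $\p$ is tight, then $\cA\otimes_{\cR_\Lambda}\kappa$ is annihilated by a dense ideal.
\end{lemma}

\begin{proof}
Lemma \ref{dichotomy}(1) gives a basis of $\Lambda$, an integer $s\geq1$, and functions $F_i(u)=P_i(u,e^u)$ on $\C^s$ with Jacobian $J$. With $\pi(z)=(\lambda_j\cdot z)_{j\leq s}$, they satisfy $\pi^*F_i\in\p$ and $\pi^*J\notin\p$.

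Suppose $\chi\in\cA_s$ vanishes at all but finitely many nondegenerate zeros of $F$. Choose a nonzero polynomial $h(u_1)$ vanishing at the remaining ones. Then $J^3h\chi\in(F)\cA_s$ by Lemma \ref{divide}. Since $\pi^*h\in S$, the image of $\pi^*\chi$ in $\cA\otimes\kappa$ is zero. These $\pi^*\chi$ generate a dense ideal, by Proposition \ref{thin} and Lemma \ref{formal}(3).
\end{proof}

\begin{lemma}\label{loose}
If $\p$ is loose, then its height $r$ is less than $d$, and:
\begin{enumerate}
\item $\Tor_i^{\cR_\Lambda}(\cB,\kappa)=0$ for $i\geq1$, where $\cB=\cA$ or $\cB=\cO_a$;
\item the map $\cA\otimes_{\cR_\Lambda}\kappa\to\prod_a(\cO_a\otimes_{\cR_\Lambda}\kappa)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{dichotomy}(2), $\cD$ has dimension $d-r$ and field of constants $\C$. Since $\p$ misses $S$, we have $\kappa\neq\C$, so $r<d$.

Choose $F_1,\dots,F_r\in\p$ and $g\notin\p$ with $g\p\subset(F_1,\dots,F_r)$. The map $D\mapsto Dz$ identifies $\cD$ with the kernel of $(\partial F_i/\partial z_j)$ over $\kappa$. So this matrix has an $r\times r$ minor $J\notin\p$. The Koszul complex of the $F_i$ resolves $\kappa$ over $(\cR_\Lambda)_\p$, and (1) follows from Corollary \ref{koszul}.

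For (2), put $X=X_r$. Cramer's rule gives vector fields $D_1,\dots,D_{d-r}$ with coefficients in $\cR_\Lambda$ which kill the $F_i$ and induce a basis of $\cD$. Let $U\subset\kappa^d$ be the span of the vectors $D^\alpha z$, where $D^\alpha$ runs over the nonempty words in the $D_i$. This space is stable under each $D_i$. The derivative of a vector in its reduced echelon basis lies in $U$ and has zero pivot entries, so it is zero. Hence $U=U_0\otimes\kappa$ for a subspace $U_0\subset\C^d$. Choose a basis of $U$ among the $D^\alpha z$, and a maximal minor $W\in\cR_\Lambda\setminus\p$ of this basis.

Let $a\in X$ with $g(a)W(a)\neq0$. Then $\p$ vanishes on the germ $(X,a)$, and the vectors $(D^\alpha z)(a)$ span $U_0$. Suppose $\lambda\in\Lambda$ and $\lambda\cdot z$ is constant on this germ. Then $\lambda$ annihilates $U_0$, so the image of $\lambda\cdot z$ in $\kappa$ is a constant. As $\p$ misses $S$, this forces $\lambda=0$.

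We can therefore apply Theorem \ref{ax} in the field of meromorphic germs on $(X,a)$. It shows that the image of $\cR_\Lambda$ there has transcendence degree at least $n+d-r=\trdeg_\C\kappa$. So $\p$ is exactly the ideal of elements of $\cR_\Lambda$ vanishing on $(X,a)$.

Now suppose $f\in\cA$ maps to zero in every $\cO_a\otimes\kappa$. For $a$ as above, there is $h\in\cR_\Lambda\setminus\p$ with $hf\in\p\cO_a$. So $f$ vanishes on $(X,a)$. Thus $gWf$ vanishes on $X$, and $J^3gWf\in\p\cA$ by Lemma \ref{divide}. This proves (2).
\end{proof}

\subsection{Enlarging the group of shifts}

The next lemma is a standard Kummer argument; compare Zilber \cite{Zil}.

\begin{lemma}\label{kummer}
If $\p$ is loose, there is a group $\Lambda_1\supset\Lambda$, of finite index, with the following property. For every prime $\q\subset\cR_{\Lambda_1}$ above $\p$ and every $\Lambda_2\supset\Lambda_1$, the ideal $\q\cR_{\Lambda_2}$ is prime.
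\end{lemma}

\begin{proof}
The map $\Lambda\to\kappa^*/\C^*$ sending $\lambda$ to $e^{\lambda\cdot z}$ is injective, since a nonzero element of its kernel would span a tight subgroup. The group $\kappa^*/\C^*$ is free abelian, as it embeds in the divisor group of a normal projective model. So $\Lambda$ has finite index in its saturation, which we identify with a group $\Lambda_1\subset\Q\Lambda$. For any $\q$ above $\p$, we have $\kappa(\q)=\kappa$, and the image of $\Lambda_1$ in $\kappa^*/\C^*$ is saturated.

Choose a basis $\mu_1,\dots,\mu_t$ of $\Lambda_2$ such that $N_1\mu_1,\dots,N_n\mu_n$ is a basis of $\Lambda_1$. Let $y_i\in\kappa$ be the image of $e^{N_i\mu_i\cdot z}$. Then
\[\cR_{\Lambda_2}\otimes_{\cR_{\Lambda_1}}\kappa=\kappa[T_1^{\pm1},\dots,T_t^{\pm1}]/(T_i^{N_i}-y_i:i\leq n).\]
A product $\prod y_i^{a_i}$ is an $N$th power in $\kappa$ only if $N$ divides every $a_i$. By Kummer theory, the displayed ring is a Laurent polynomial ring over a field. By freeness it contains $\cR_{\Lambda_2}/\q\cR_{\Lambda_2}$.
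\end{proof}

The following substitutes for the existence of associated primes over $\cR$.

\begin{prop}\label{socle}
Every nonzero $S^{-1}\cR$-module $M$ has a nonzero submodule which embeds in an $S^{-1}\cR$-module of one of two types:
\begin{enumerate}
\item[(a)] a module on which the action of some $\cR_\Lambda$ factors through $\kappa(\p)$, with $\p$ tight;
\item[(b)] the module $\cR\otimes_{\cR_\Lambda}\kappa(\p)$, with $\p$ loose.
\end{enumerate}
\end{prop}

\begin{proof}
Over each $\cR_\Lambda$ the module $M$ has associated primes, and they miss $S$. Write $M[\p]$ for the submodule killed by $\p$.

Suppose some associated prime is tight. Then some maximal associated prime $\p$ is tight. The module $M[\p]$ is nonzero and torsion-free over $\cR_\Lambda/\p$. So it embeds in its localization at $\p$, which has type (a).

Otherwise all associated primes, for all $\Lambda$, are loose, and so have height less than $d$. Choose $\Lambda$ and an associated prime $\p$ with height $r$ as large as possible. Take $\Lambda_1$ from Lemma \ref{kummer}. Choose $x\in M[\p]$ whose annihilator $\q$ in $\cR_{\Lambda_1}$ is prime. The extension $\cR_\Lambda\subset\cR_{\Lambda_1}$ is finite and flat, so maximality of $r$ shows that $\q$ has height $r$ and lies above $\p$.

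For $\Lambda_2\supset\Lambda_1$, the annihilator of $x$ in $\cR_{\Lambda_2}$ contains the prime $\q\cR_{\Lambda_2}$, which has height $r$. If the inclusion were strict, a minimal prime over the annihilator would be associated to $M$ and have greater height. So the annihilator of $x$ in $\cR$ is $\q\cR$. Therefore $S^{-1}\cR x$ embeds in $\cR\otimes_{\cR_{\Lambda_1}}\kappa(\q)$.
\end{proof}

\section{Flatness}\label{flat}

Let $\ell=\lambda\cdot z-c$ be a generator of $S$. After a real linear change of coordinates, $\ell=z_d-c$.

\begin{lemma}\label{restrict}
Restriction to $\{\ell=0\}$ gives isomorphisms $\cA_d/\ell\cong\cA_{d-1}$ and $\cH_d/\ell\cong\cH_{d-1}$. A negligible $\cA_{d-1}$-module is negligible over $\cA_d$.
\end{lemma}

\begin{proof}
Let $f=F/(\ell^ks)$ be entire, where $F\in\cR$ and $s\in S$ is prime to $\ell$. On the hyperplane we have $k!\,sf=\partial^kF/\partial z_d^k$, so $f$ restricts to an element of $\cH_{d-1}$. Functions independent of $z_d$ give surjectivity. Both rings are closed under entire quotients by $\ell$, which identifies the kernels. The last claim is Lemma \ref{formal}(3).
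\end{proof}

Likewise $\cO_a/\ell$ is the local ring of the hyperplane at $a$ if $\ell(a)=0$, and is zero otherwise.

\begin{prop}\label{tor}
Let $\cB=\cA$ or $\cB=\cO_a$. For every $\cH$-module $M$ and every $i\geq1$, the module $\Tor_i^\cH(\cB,M)$ is negligible. In particular, $\cO_a$ is flat over $\cH$.
\end{prop}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. The class of modules with the stated property is closed under extensions, filtered colimits, and kernels of surjections.

Suppose $\ell M=0$. As $\ell$ is a nonzerodivisor on $\cH$ and $\cB$,
\[\Tor_i^\cH(\cB,M)=\Tor_i^{\cH/\ell}(\cB/\ell,M).\]
So Lemma \ref{restrict} and induction apply. It follows that all $S$-torsion modules have the property.

Next suppose $M$ is a module over $S^{-1}\cH=S^{-1}\cR$. Then
\[\Tor_i^\cH(\cB,M)=\Tor_i^\cR(\cB,M)=\varinjlim_\Lambda\Tor_i^{\cR_\Lambda}(\cB,M).\]
Fix $\Lambda$ and put $R=S^{-1}\cR_\Lambda$. Consider the class of $R$-modules for which $\Tor_i^{\cR_\Lambda}(\cB,-)$ is negligible for all $i\geq1$. It has the same closure properties. It contains each $\kappa(\p)$ with $\p$ loose, by Lemma \ref{loose}(1). It contains each $\kappa(\p)$ with $\p$ tight by Lemma \ref{tight}, because the Tor groups are modules over $\cA\otimes\kappa(\p)$.

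By Noetherian induction this class contains every $R/\p R$. Indeed, the cokernel of $R/\p R\to\kappa(\p)$ is a directed union of modules having finite filtrations by modules $R/\q R$ with $\q\supsetneq\p$. So the class contains all $R$-modules.

For general $M$, the map $M\to S^{-1}M$ has $S$-torsion kernel and cokernel, and the closure properties apply. Flatness follows from Lemma \ref{formal}(2).
\end{proof}

\section{The proof of Theorem \ref{main}}\label{final}

Call an $\cH$-module $M$ \emph{good} if $N(M)$ is negligible.

\begin{lemma}\label{closure}
Good modules are closed under submodules, extensions and directed unions.
\end{lemma}

\begin{proof}
Let $M'\subset M$. The kernel of $N(M')\to N(M)$ lies in the image of $\Tor_1^\cH(\cA,M/M')$, which is negligible. This handles submodules.

Since each $\cO_a$ is flat, an element of $\cA\otimes M'$ whose image lies in $N(M)$ must lie in $N(M')$. So the sequence $N(M')\to N(M)\to N(M/M')$ is exact, which handles extensions. For the same reason, if $M$ is a directed union of submodules $M_j$, then $N(M)$ is the union of the images of the $N(M_j)$.
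\end{proof}

\begin{proof}[Proof of Theorem \ref{localglobal}]
We show by induction on $d$ that every module is good. The case $d=0$ is trivial. Modules killed by a generator of $S$ are good by Lemma \ref{restrict} and induction. By Lemma \ref{closure}, so are all $S$-torsion modules. The quotient of $M$ by its $S$-torsion embeds in $S^{-1}M$, so we may assume that $M$ is an $S^{-1}\cR$-module.

Modules of type (a) in Proposition \ref{socle} are good by Lemma \ref{tight}. Modules of type (b) are good by Lemma \ref{loose}(2), since
\[\cB\otimes_\cH\big(\cR\otimes_{\cR_\Lambda}\kappa(\p)\big)=\cB\otimes_{\cR_\Lambda}\kappa(\p)\]
for $\cB=\cA$ and $\cB=\cO_a$. So every nonzero $S^{-1}\cR$-module has a nonzero good submodule.

By Zorn's lemma, $M$ has a maximal good $S^{-1}\cR$-submodule $M'$. If $M'\neq M$, a nonzero good submodule of $M/M'$ would give a larger one. Hence $M$ is good.
\end{proof}

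\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be the quotient of $\cH^{(I)}$ by the submodule generated by $\cF$. Every continuous linear functional on $\cE^I$ has the form $\phi\mapsto(G\phi)(0)$, where $G\in\cA^{(I)}$ and $G\phi=\sum_iG_i\phi_i$. Suppose such a functional vanishes on the exponential solutions. By translation invariance, $G\psi=0$ for every exponential solution $\psi$. By the Hahn--Banach theorem, it suffices to show that $G\phi=0$ for every solution $\phi$.

Fix $a\in\C^d$. The action of $\cA$ on $E_a=\C[x]e^{a\cdot x}$ extends to $\cO_a$ by
\[f\cdot(Pe^{a\cdot x})=\big(f(a+\partial_x)P\big)e^{a\cdot x}.\]
This identifies $E_a$ with $\varinjlim_k\operatorname{Hom}_\C(\cO_a/\mathfrak m_a^k,\C)$, the injective hull of the residue field. So homomorphisms to $E_a$ separate the points of every $\cO_a$-module. A homomorphism $\cO_a\otimes M\to E_a$ sends the standard generators to an exponential solution $\psi$, and sends $G$ to $G\psi=0$. Thus $G$ is zero in $\cO_a\otimes M$.

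The class of $G$ therefore lies in $N(M)$. By Theorem \ref{localglobal} it is killed by a dense ideal. Any solution $\phi$ defines an $\cA$-linear map $\cA\otimes M\to\cE$ taking this class to $G\phi$. So a dense ideal kills $G\phi$, and $G\phi=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pointwise}]
The linear functionals that are continuous for pointwise convergence are the finitely supported measures. By the Hahn--Banach theorem, $V$ is therefore the space of continuous solutions of a system $\cF\subset\cR$ of difference equations. Convolution with an approximate identity shows that smooth solutions are locally uniformly dense in $V$. Now apply Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{vdDM96}

\bibitem[Ax71]{Ax}
J.~Ax. On Schanuel's conjectures. \emph{Ann. of Math. (2)}, 93:252--268, 1971.

\bibitem[BaT19]{BTs}
B.~Bakker and J.~Tsimerman. The Ax--Schanuel conjecture for variations of Hodge structures. \emph{Invent. Math.}, 217:77--94, 2019.

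\bibitem[BeT80]{BTa}
C.~A. Berenstein and B.~A. Taylor. Interpolation problems in $\C^n$ with applications to harmonic analysis. \emph{J. Analyse Math.}, 38:188--254, 1980.

\bibitem[BY86]{BY1}
C.~A. Berenstein and A.~Yger. Ideals generated by exponential-polynomials. \emph{Adv. Math.}, 60:1--80, 1986.

\bibitem[BY95]{BY2}
C.~A. Berenstein and A.~Yger. Exponential polynomials and $\mathcal D$-modules. \emph{Compositio Math.}, 95:131--181, 1995.

\bibitem[BN17]{BN}
G.~Binyamini and D.~Novikov. The Pila--Wilkie theorem for subanalytic families: a complex analytic approach. \emph{Compos. Math.}, 153:2171--2194, 2017.

\bibitem[Bis64]{Bis}
E.~Bishop. Conditions for the analyticity of certain sets. \emph{Michigan Math. J.}, 11:289--304, 1964.

\bibitem[vdDM96]{vdDM}
L.~van den Dries and C.~Miller. Geometric categories and o-minimal structures. \emph{Duke Math. J.}, 84:497--540, 1996.

\bibitem[Ehr70]{Ehr}
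L.~Ehrenpreis. \emph{Fourier analysis in several complex variables}. Wiley-Interscience, New York, 1970.

\bibitem[GL97]{GL}
H.~Gl\"using-L\"uer\ss en. A behavioral approach to delay-differential systems. \emph{SIAM J. Control Optim.}, 35:480--499, 1997.

\bibitem[Gur75]{Gur}
D.~I. Gurevich. Counterexamples to a problem of L.~Schwartz. \emph{Funct. Anal. Appl.}, 9:116--120, 1975.

\bibitem[LS07]{LS}
M.~Laczkovich and L.~Sz\'ekelyhidi. Spectral synthesis on discrete Abelian groups. \emph{Math. Proc. Cambridge Philos. Soc.}, 143:103--120, 2007.

\bibitem[Mal56]{Mal}
B.~Malgrange. Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution. \emph{Ann. Inst. Fourier}, 6:271--355, 1956.

\bibitem[Pal70]{Pal}
V.~P. Palamodov. \emph{Linear differential operators with constant coefficients}. Springer, Berlin, 1970.

\bibitem[Sch47]{Sch}
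L.~Schwartz. Th\'eorie g\'en\'erale des fonctions moyenne-p\'eriodiques. \emph{Ann. of Math. (2)}, 48:857--929, 1947.

\bibitem[Sko72]{Sko}
H.~Skoda. Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 5:545--579, 1972.

\bibitem[Zil06]{Zil}
B.~Zilber. Covers of the multiplicative group of an algebraically closed field of characteristic zero. \emph{J. London Math. Soc. (2)}, 74:41--58, 2006.

\end{thebibliography}

\end{document}
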